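# Theta lifts and rank two regulators of abelian surfaces over real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a modular abelian surface with real multiplication over a real quadratic field, with no further geometric endomorphisms and with a prime of potentially toric reduction. The $L$-function of the transcendental part of $H^2(S)$ has a double zero at $s=1$. We construct two classes in $CH^2(S,1)$ and prove that their regulator determinant is a non-zero algebraic multiple of the leading term, as Beilinson's conjecture predicts. We prove the same for products of two elliptic curves, under a non-vanishing hypothesis on quadratic twists. The classes come from special cycles on GSpin Shimura varieties. Their regulator matrix is a period matrix of a Hilbert–Siegel variety, whose determinant we compute by a theta lift to $Mp_4$.

## 1. Introduction

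### 1.1. Background and main results

Beilinson's conjectures describe the leading term at $s=1$ of the $L$-function of $H^2$ of a surface as a determinant of integrals $\int_Y\log|f|\cdot\alpha$. Formulas of this kind are known for products of modular curves [Be], and for Hilbert modular surfaces and products of Shimura curves over $\mathbb Q$ (see [Ra]). Their proofs rest on modular units, and the relevant factor of the $L$-function has a simple zero. Over a totally real field $F\neq\mathbb Q$, Shimura curves have no cusps, and the zero has order $[F:\mathbb Q]$.

Garcia [Ga] considered the meromorphic functions of Borcherds and Bruinier [Bo, Br] on special divisors, and related their currents to regularized theta lifts from $Sp_4$. Ma [Ma] arranged such functions into a complex of Gersten type. Neither paper produces cycles whose regulators account for a leading term. In rank two, A'Campo, Bekki and Horawa [ABH] verified the conjecture numerically for many abelian surfaces over $\mathbb Q$. They proved it for some modular Jacobians, where it reduces to Siegel units.

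The goal of this paper is to prove a rank two formula where no modular units are available. Let $F$ be a real quadratic field with embeddings $\sigma_1,\sigma_2$, and let $S$ be an abelian surface over $F$. We assume the following throughout.

- **(S1)** The algebra $E=\mathrm{End}(S)\otimes\mathbb Q$ is a real quadratic field or $\mathbb Q\times\mathbb Q$, and $S$ has no further endomorphisms over $\overline F$.
- **(S2)** $S$ is modular. Thus the two homomorphisms $\iota_1,\iota_2:E\to\mathbb R$ give cuspidal representations $\pi_1,\pi_2$ of $PGL_2(\mathbb A_F)$ of parallel weight two. This is automatic if $E=\mathbb Q\times\mathbb Q$, by [FLS].
- **(S3)** $S$ has potentially totally toric reduction at some prime $v_0$.

By (S1) and Faltings's theorem, the $\pi_i$ are not dihedral and are not twists of each other. The transcendental part $M$ of $H^2(S)$ has rank four, and $L(M,s)=L(s-1,\pi_1\times\pi_2)$. Write $a\sim b$ if $a\in\overline{\mathbb Q}^\times b$. The functional equation shows that $L(M,s)$ vanishes to order exactly two at $s=1$, and that
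$$L''(M,1)\sim\pi^{-4}L(1,\pi_1\times\pi_2).\tag{1.1}$$

For $\sigma\in\{\sigma_1,\sigma_2\}$, let $\omega_{i,\sigma}$ be a non-zero holomorphic $1$-form on $S_\sigma$, defined over $\overline{\mathbb Q}\cap\mathbb R$, on which $E$ acts through $\iota_i$. For $\xi=\sum_k(Y_k,f_k)\in CH^2(S,1)$ put
$$r_\sigma(\xi)=\frac1{2\pi i}\sum_k\int_{Y_{k,\sigma}(\mathbb C)}\log|f_k|\cdot\omega_{1,\sigma}\wedge\overline{\omega_{2,\sigma}}.$$
Applying complex conjugation on $S_\sigma(\mathbb C)$ shows that this number is real. The map $(r_{\sigma_1},r_{\sigma_2})$ is the Beilinson regulator of $M$. In these coordinates, Beilinson's rational structure on the determinant of Deligne cohomology is generated by an algebraic number.

**Theorem 1.1.** *Assume that $E$ is a field. Then there exist $\xi_1,\xi_2\in CH^2(S,1)\otimes\mathbb Q$ such that*
$$\det\big(r_{\sigma_i}(\xi_j)\big)\sim L''(M,1).\tag{1.2}$$

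This follows from a statement that also covers products of elliptic curves.

**Theorem 1.2.** *The conclusion of Theorem 1.1 holds for every $S$ satisfying (S1)–(S3) and the following condition.*

**(NV)** *There are Hecke characters $\chi^+,\chi^-$ of $F$ of order at most two such that $\chi^+\chi^-$ is non-trivial at both real places and trivial at the primes of bad reduction of $S$, and $L(\frac12,\pi_i\otimes\chi^\pm)\neq0$ for $i=1,2$.*

For a product of elliptic curves, (NV) holds if both curves have analytic rank zero over a totally imaginary quadratic extension of $F$ in which their bad primes split. We do not prove that (NV) always holds for such products. In both theorems, the full conjecture also asks for a rational factor in (1.2), for integrality of the classes, and for an upper bound on the rank. We prove none of these three statements.

The proof has two geometric steps. First, we construct classes in $CH^2(X,1)$, for $X$ a cover of part of a product of Shimura curves, from a Čech cocycle on a Hilbert–Siegel variety $A$ of genus two. Their regulators are the coordinates of theta lifts in a rational basis of $H^1(A,\omega^2)$ (Proposition 3.3). Second, we show that a theta kernel for $(Mp_4,O(3,2))$ defines an algebraic class in coherent cohomology (Theorem 3.4). This kernel moves the problem to the middle degree cohomology of a square root of the canonical bundle. There Serre duality computes the determinant.

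Several ideas come from earlier work.

- Motivic classes are expected to govern such period matrices by the conjectures of Prasanna and Venkatesh [PV] and their coherent versions [Ho, HP]. The use of Serre duality over a real quadratic field appears in [Ho], for Hilbert modular forms of weight one.
- A Kudla program for higher Chow groups is raised as a problem in [Ma]. We recall that a version involving higher coherent cohomology has been proposed in lectures by L. Xiao and his collaborators.
- Enlarging a quadratic space and dividing by theta series is the embedding trick of [Bo, YZZ, HM]. We apply it to cochains.
- Our Schwartz forms extend those of [KM, FM]. Rationality of theta lifts in the higher coherent cohomology of Siegel threefolds goes back to [HK].
- The proof of Proposition 2.1 adapts an argument given by Pollack [Po] over $\mathbb Q$.

### 1.2. Outline of the paper

Section 2 collects the facts we need on orthogonal Shimura varieties, special cycles and Hilbert–Siegel varieties. Section 3 introduces the Schwartz forms and carries out the two geometric steps. Section 4 computes the norms of the theta lifts and proves Theorem 1.2. Section 5 treats real multiplication and deduces Theorem 1.1.

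### 1.3. Notation

- We regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$. From now on *rational* means defined over $\overline{\mathbb Q}$, unless another field is named.
- Chow groups have $\mathbb Q$-coefficients. Coherent cohomology is algebraic, unless the space carries the superscript $an$.
- $\mathbb A$ and $\mathbb A_f$ denote the adeles and finite adeles of $F$, and $\mathrm{Nm}$ is the norm to $\mathbb Q$. Weil representations use the standard additive character.
- $L$-functions have no archimedean factors. Inner products of automorphic forms and theta integrals use measures of total mass one.
- $\mathbb H$ is the Siegel upper half space of genus two. For a pair of vectors $x=(x_1,x_2)$ we put $T(x)=\frac12((x_i,x_j))$. For $\tau\in\mathbb H^2$ we put $q^T=\exp(2\pi i\sum_\sigma\mathrm{tr}\,\sigma(T)\tau_\sigma)$.

## 2. Shimura varieties and generating series

### 2.1. Orthogonal Shimura varieties

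A real quadratic space of signature $(n,2)$ has a connected symmetric domain $\mathbb D$, with tautological line bundle $\mathcal L$ and an isomorphism $\Omega^1\cong\mathcal L\otimes(\mathcal L^\perp/\mathcal L)$. We use two kinds of quadratic spaces $V$ over $F$.

We say that $V$ has *type I* if its signature is $((n,2),(n+2,0))$. At a neat level, $GSpin(V)$ defines a smooth projective variety $X_V$ over $F$. Its base change $X_{V,\sigma_2}$ is the Shimura variety of the space with the same finite completions and with the two signatures interchanged. This identification respects Hecke operators, special cycles and morphisms of Shimura data (see [Mi, GaS]). For $n\geq6$ one has $H^1(X_{V,\sigma},\mathbb C)=0$, and $H^2(X_{V,\sigma},\mathbb C)$ has type $(1,1)$, by [VZ].

We say that $V$ has *type II* if its signature is $((n,2),(n,2))$. A neat congruence quotient $Y=\Gamma\backslash\mathbb D^2$ has a canonical model over $\overline{\mathbb Q}$. So do the bundles $\mathcal L_\sigma$ and $\mathcal L_\sigma^\perp/\mathcal L_\sigma$. These models are compatible with the description of $\Omega^1$ and with restriction to special subvarieties. On the subvariety orthogonal to $x\in V$, the vector $x$ is a rational section of $\mathcal L_\sigma^\perp/\mathcal L_\sigma$ [Mi].

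### 2.2. Special cycles

Let $V$ have type I and let $\varphi\in\mathcal S(V(\mathbb A_f)^2)$. Kudla's generating series
$$Z_V(\varphi)=\sum_{T\geq0}Z(T,\varphi)q^T$$
has coefficients in $CH^2(X_V)$. If $U$ is totally positive definite, then [YZZ, §3] gives
$$Z_{V\oplus U}(\varphi\otimes\varphi_U)|_{X_V}=Z_V(\varphi)\cdot\sum_{y\in U^2}\varphi_U(y)q^{T(y)}.\tag{2.1}$$

**Proposition 2.1.** *Let $n\geq6$ be even and let $\varphi$ be $\mathbb Q$-valued. Then $Z_V(\varphi)\in CH^2(X_V)\otimes_{\mathbb Q}\mathcal M$, where $\mathcal M$ is the space of Hilbert–Siegel modular forms of weight $\kappa=(n+2)/2$ and some level $\Gamma(N)$ with Fourier coefficients in $\mathbb Q$.*

*Proof.* Let $\lambda$ be a linear form on $CH^2(X_V)$. By [YZZ, Theorem 1.2], $\lambda(Z_V(\varphi))$ is modular provided that $\lambda(Z_V(\varphi'))$ converges absolutely for all $Sp_4(\mathbb A_f)$-translates $\varphi'$ of $\varphi$. Since $\mathcal M$ is finite dimensional, it suffices to prove this convergence.

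The coefficients with singular $T$ lie in $c_1(\mathcal L)\cdot CH^1(X_V)$. This space injects into cohomology, because $H^1=0$ and by hard Lefschetz. The series of cohomology classes is modular by [KM]. Subtracting from $\lambda$ a form that factors through cohomology, we may therefore assume that all singular coefficients vanish.

Put $a(T,\varphi')=|\lambda(Z(T,\varphi'))|\,\mathrm{Nm}(\det T)^{-\kappa/2}$. Translating $\varphi'$ by the unipotent radical of the Siegel parabolic does not change $a$. Moreover $a({}^tgTg,\varphi')=a(T,g\varphi')$ for $g$ in the Levi subgroup $GL_2(F)$. By the Iwasawa decomposition and finiteness of the class number, these operations move every $\varphi'$ into a fixed finite set $\mathcal X_0$. Let $a^*(R)$ be the maximum of $a(T,\varphi')$ over $\varphi'\in\mathcal X_0$ and $\mathrm{Nm}(\det T)\leq R$. It is finite by reduction theory. We will show that
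$$a^*(R)\leq R\,a^*(R^{2/3})\quad\text{for large }R.\tag{2.2}$$
This gives $a^*(R)\ll R^3$, and hence convergence.

By reduction theory it suffices to bound $a(T,\varphi')$ when $\varphi'$ lies in a fixed finite set $\mathcal X_1$ and both conjugates of $m=T_{22}$ have size comparable to some $\mu$ with $1\ll\mu\ll R^{1/4}$. The $m$-th Fourier–Jacobi coefficient of $\lambda(Z_V(\varphi'))$ is a Jacobi cusp form, and it depends $SL_2(F)$-equivariantly on $\varphi'$. This follows from the modularity of special divisors, applied on the special divisors of $X_V$ [YZZ, Theorem 1.3 and §4].

Enlarge $\mathcal X_1$ by finitely many $SL_2(F)$-translates. The supremum $\|f\|$ of the invariant norms of these Jacobi forms may then be taken over points $(\tau,z)$ where both components of $y=\mathrm{Im}\,\tau$ are at least $\varepsilon$. Neither $\mathcal X_1$ nor $\varepsilon>0$ depends on $m$.

For a matrix $T'$ with $T'_{22}=m$ and $T'_{12}=r/2$, put $\delta=\det(T')/m$ and $b(T',\varphi')=\mathrm{Nm}(m)^{\kappa/2}a(T',\varphi')$. The corresponding term of the Jacobi form has invariant norm
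$$b(T',\varphi')\,\mathrm{Nm}(\delta y)^{\kappa/2}\exp\Big(-2\pi\,\mathrm{tr}\big(\delta y+my(\mathrm{Im}(z)/y+r/2m)^2\big)\Big).$$
Taking $y=1/\delta$, and choosing $z$ so that the square vanishes, shows that $b\ll\|f\|$. Summing instead over $r$, with $y\geq\varepsilon$, gives
$$\|f\|\ll\mu\sum_\delta e^{-\pi\varepsilon\,\mathrm{tr}\,\delta}\max_{r,\varphi'}b(T',\varphi').$$
The numbers $\delta$ are totally positive and $m\delta$ lies in a fixed lattice, so $\sum_\delta e^{-\pi\varepsilon\,\mathrm{tr}\,\delta/2}\ll\mu^2$. For a large constant $C$, the terms with $\mathrm{tr}\,\delta>C\log R$ therefore contribute at most $\|f\|/2$. It follows that $a(T,\varphi')\ll\mu^3\max a(T',\varphi'')$, where $\varphi''\in\mathcal X_1$ and $\mathrm{Nm}(\det T')\ll\mu^2\log^2R$. Returning from $\mathcal X_1$ to $\mathcal X_0$ changes $\mathrm{Nm}(\det T')$ by a bounded factor. This proves (2.2). ∎

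### 2.3. Hilbert–Siegel varieties

Let $A=\Gamma\backslash\mathbb H^2$ have sufficiently small level. It has dimension six, and the boundary of its minimal compactification $A^{min}$ has dimension two. Let $\overline A$ be a smooth projective toroidal compactification, with boundary divisor $D$.

For $k\in\frac12\mathbb Z$, let $\omega^k$ be the line bundle of modular forms of parallel weight $k$. We give it the rational structure defined by algebraic Fourier coefficients. For $\Gamma=\Gamma(N)$ and $k\in\mathbb Z$, the forms with coefficients in $\mathbb Q$ define a model over $\mathbb Q$ [Sh2]. The map $f\mapsto(2\pi i)^6f\,d\tau$ is a rational isomorphism from $\omega^3(-D)$ to the canonical bundle.

The cohomology of $\omega^k$ on $\overline A$ is computed by slowly increasing Dolbeault forms, and that of $\omega^k(-D)$ by rapidly decreasing ones [H1]. This statement is local on $\overline A$, so it also holds for half-integral $k$.

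**Lemma 2.2.** *We have $H^1(\overline A,\omega^k)=H^1(A,\omega^k)$, and $H^3(\overline A,\omega^k)$ injects into $H^3(A,\omega^k)$. For $q\leq3$, a class in $H^q(A,\omega^k)_{\mathbb C}$ is determined by its integrals against compactly supported closed forms. Every class in $H^5(\overline A,\omega^{3-k}(-D))_{\mathbb C}$ has a compactly supported representative.*

*Proof.* Let $\varpi:\overline A\to A^{min}$ be the projection. Choose an effective divisor $D'$ with support $D$ such that $-D'$ is $\varpi$-ample. For $m\geq0$ put $\mathcal G_m=\omega^{3-k}(-D-mD')$. This is the canonical bundle twisted by a $\varpi$-nef line bundle. Hence $R^i\varpi_*\mathcal G_m=0$ for $i>0$, by relative Kawamata–Viehweg vanishing.

The boundary of $A^{min}$ is a union of three affine open sets. These sets and their intersections have bases of Stein neighbourhoods, by Siu's theorem. So the sheaf of analytic germs of $\mathcal G_m$ along $D$ has no cohomology in degrees $\geq3$. Therefore
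$$H^j_c(A^{an},\omega^{3-k})\to H^j(\overline A,\mathcal G_m)_{\mathbb C}$$
is onto for $j\geq3$ and bijective for $j\geq4$. Now apply Serre duality and use $H^q(A,\omega^k)=\varinjlim_mH^q(\overline A,\omega^k(mD'))$. ∎

We write forms in invariant frames that are unitary up to algebraic constants. The norm of a form is the mean square norm of its coefficients. The Serre pairing is $\int_A\eta\wedge\eta'\wedge d\tau$. Since $\mathrm{vol}(A)\sim\pi^6$, it is an algebraic multiple of $\pi^6$ times the mean value of the contraction of $\eta$ and $\eta'$.

The pairing of two closed cusp forms depends only on their classes in $H^*(\overline A,\omega^\bullet)$, and it is algebraic if both classes are rational. Now suppose that two planes of closed cusp forms are exchanged by the antilinear Hodge star, which conjugates their coefficients. If they have bases $b_1,b_2$ and $b_1',b_2'$ with rational classes, then the determinant of the pairing gives
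$$\|b_1\wedge b_2\|\cdot\|b_1'\wedge b_2'\|\sim\pi^{-12}.\tag{2.3}$$
Here $\|b_1\wedge b_2\|^2$ denotes the Gram determinant.

Finally, let $U=F^8$ with the sum of squares. Let $p$ be either $1$ or the pluriharmonic polynomial $p_U(y)=\det((e_i,y_j))^2$, where $e_1,e_2$ span an isotropic plane in $\mathbb Q(\sqrt{-1})^8$. Consider the theta series
$$\sum_{y\in U^2}\varphi_U(y)\,p(\sigma_1y)\,p(\sigma_2y)\,q^{T(y)}.\tag{2.4}$$
They are cusp forms when $p=p_U$.

**Lemma 2.3.** *For either $p$, there are finitely many $\mathbb Q$-valued functions $\varphi_1,\dots,\varphi_h$ whose series (2.4) have no common zero on $\mathbb H^2$.*

*Proof.* Choose an integral $y_0$ with $p(\sigma_1y_0)p(\sigma_2y_0)\neq0$. As $N\to\infty$, the series attached to the class of $y_0$ modulo $N$ tends to its $y_0$-term, which vanishes nowhere. So the whole family has no common zero. The common zeros of a finite dimensional $Sp_4(\mathcal O_F)$-stable subfamily form an algebraic subset of $Sp_4(\mathcal O_F)\backslash\mathbb H^2$. The lemma follows by noetherianity. ∎

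## 3. Theta functions and higher Chow cycles

### 3.1. Forms in the Fock model

Let $V$ be a real quadratic space of signature $(n,2)$. The polynomial multiples of the Gaussian in $\mathcal S(V^2)$ form the Fock model
$$\mathcal F=\mathbb C[z_{\alpha i},u_i,u_i'],\qquad 1\leq\alpha\leq n,\quad i=1,2.$$
The variable $z_{\alpha i}$ acts as $\sqrt\pi\,x_{\alpha i}-(2\sqrt\pi)^{-1}\partial/\partial x_{\alpha i}$, where $x_{\alpha i}$ is a positive coordinate. The variables $u_i,u_i'$ belong to the two isotropic lines of the complexified negative plane. The polynomials with algebraic coefficients form a rational structure on $\mathcal F$. It is stable under both Lie algebras, and its inner products are algebraic.

Elements of $\mathcal F$, tensored with frames and equivariant under the maximal compact subgroups, define differential forms on $\mathbb H\times\mathbb D$. Let $\zeta_\alpha$ and $t_{ij}=t_{ji}$ be the standard $(1,0)$-coframes on $\mathbb D$ and $\mathbb H$. After scaling them by algebraic constants, the formulas for the Fock model in [KM] give
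$$\overline\partial=\sum_{\alpha,i}\overline\zeta_\alpha\big(z_{\alpha i}u_i-\partial_{z_{\alpha i}}\partial_{u_i'}\big)+\sum_{i,j}\overline t_{ij}\big(\Delta_{ij}-2u_iu_j'\big),$$
$$\partial_{\mathbb D}=\sum_{\alpha,i}\zeta_\alpha\big(z_{\alpha i}u_i'-\partial_{z_{\alpha i}}\partial_{u_i}\big),$$
where $\Delta_{ij}=\sum_\alpha\partial_{z_{\alpha i}}\partial_{z_{\alpha j}}$. Define
$$\beta_i=\sum_\alpha z_{\alpha i}\overline\zeta_\alpha-2\sum_ju_j'\overline t_{ij},\qquad\gamma_i=\sum_\alpha z_{\alpha i}\zeta_\alpha,\qquad\Lambda=\beta_1\wedge\beta_2,\qquad G=\gamma_1\wedge\gamma_2.$$
Put $\Lambda_1=\beta_2$, $\Lambda_2=-\beta_1$, $G_1=\gamma_2$ and $G_2=-\gamma_1$. A superscript $j$ denotes the part of degree $j$ in $\overline t$. The Kudla–Millson form of genus two is a non-zero algebraic multiple of $\pi^{-2}G\wedge\Lambda^0$. We also need
$$\Psi=\sum_{i,j}G_j\wedge\overline t_{ij}\wedge\Lambda_i^0.$$

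Let $\mathcal H_k$ be the space of polynomials $p(z)$ that are killed by all $\Delta_{ij}$ and satisfy $p(zg)=\det(g)^kp(z)$ for $g\in GL_2$. We use the same symbol for the associated bundle of polynomials on $(\mathcal L^\perp/\mathcal L)^2$. The assignment
$$\Phi_k:p\mapsto\pi^{1-k}p(z)\Lambda$$
defines a $(0,2)$-form on $\mathbb H\times\mathbb D$ with values in $\omega^{n/2+k}\boxtimes(\mathcal L^2\otimes\mathcal H_k^\vee)$.

**Lemma 3.1.** *We have $\overline\partial\Phi_k=0$ and $\overline\partial_{\mathbb H}(G\wedge\Lambda^0)=2\,\overline\partial_{\mathbb D}\partial_{\mathbb D}\Psi$.*

*Proof.* The multiplication terms of $\overline\partial$ add up to $\sum_iu_i\beta_i$, which kills $p\Lambda$. The terms in which both derivatives fall on $p$ vanish because $p\in\mathcal H_k$. Those in which both fall on $\Lambda$ vanish because $\overline\zeta_\alpha\wedge\overline\zeta_\alpha=0$. In the remaining terms, the coefficient of $\partial_{z_{\alpha i}}p$ is
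$$2\sum_j(\overline\zeta_\alpha\wedge\overline t_{ij}+\overline t_{ij}\wedge\overline\zeta_\alpha)\wedge\Lambda_j=0.$$

The coefficients of $G$ lie in $\mathcal H_1$, so $\overline\partial_{\mathbb H}(G\wedge\Lambda^0)=-\overline\partial_{\mathbb D}(G\wedge\Lambda^1)$. Since $\gamma_i\wedge G_j=\delta_{ij}G$, we have
$$\partial_{\mathbb D}\Psi=\sum_{i,j}u_j'\,G\wedge\overline t_{ij}\wedge\Lambda_i^0=-\tfrac12G\wedge\Lambda^1.\qquad∎$$

**Lemma 3.2.** *Let $k\geq2$ and $x\in V^2$. Let $w$ be a local frame of $\mathcal L$, and put $s_i=(x_i,w)$. Restrict $q^{-T(x)}\Phi_k(p)(x)$ to $\{iy1_2\}\times\mathbb D$. As $y\to\infty$, this form converges as a current to*
$$c_k\,p(x)\,\overline\partial(1/s_1)\wedge\overline\partial(1/s_2)\otimes w^2$$
*if $T(x)>0$, and to zero otherwise. Here $c_k\in\overline{\mathbb Q}^\times$.*

*Proof.* A polynomial $P(z)$ corresponds to $(e^{-(\Delta_{11}+\Delta_{22})/2}P)(2\sqrt\pi x)$ times the Gaussian. The polynomial $p\Lambda^0$ has degree $k+1\geq3$ in the second column of $z$, and it is killed by $\Delta_{22}^2$. So our form vanishes when $x_2=0$. By $SO(2)$-equivariance it vanishes whenever $x_1,x_2$ are dependent.

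For independent $x_1,x_2$, use a suitably scaled unitary frame. The term of top degree is an algebraic multiple of
$$\pi^2y^2e^{-2\pi y|s|^2}\,p(x_+)\,\nabla\overline s_1\wedge\nabla\overline s_2,$$
where $x_+$ is the positive part of $x$. The other terms are $O(ye^{-2\pi y|s|^2})$, locally uniformly. The section $s=(s_1,s_2)$ has zeros only if $T(x)>0$, and then it vanishes transversally. The claim follows from $2ye^{-2\pi y|s_i|^2}\to\delta_0(s_i)$ and $\overline\partial(1/s_i)=\pi\delta_0(s_i)\,d\overline s_i$. ∎

For a space $V$ over $F$ and a Schwartz form $\Phi$, we write $\theta(\Phi,\varphi)=\sum_{x\in V^2}\varphi(x)\Phi(x)$. Here we use $\Phi$ at each indefinite place and the Gaussian at a definite place.

### 3.2. Classes in $CH^2(X,1)$

For $\xi=\sum(Y_k,f_k)$ on a surface $X$ over $F$, and a closed $(1,1)$-form $\alpha$ on $X_\sigma$, put
$$r_\sigma(\xi,\alpha)=\frac1{2\pi i}\sum_k\int_{Y_{k,\sigma}(\mathbb C)}\log|f_k|\cdot\alpha.$$
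This depends only on the cohomology class of $\alpha$.

**Proposition 3.3.** *Let $V$ have type I with $n=2$, let $\varphi$ be $\mathbb Q$-valued, and let $X=X_V$ have sufficiently small level. There is a Hilbert–Siegel variety $A$ of some level $\Gamma(N)$ such that every $\mathbb Q$-linear form $\ell$ on $H^1(A_{\mathbb Q},\omega^2)$ gives a class $\xi_\ell\in CH^2(X,1)$ with the following property.*

*Let $\sigma\in\{\sigma_1,\sigma_2\}$, and let $\alpha$ be a closed $(1,1)$-form on $X_\sigma$ that is orthogonal to all divisor classes. Then the $(0,1)$-form*
$$t(\alpha)=\pi^{-2}\int_{X_\sigma}\theta(\Psi,\varphi)\wedge\alpha$$
*is closed, its class comes from $H^1(A,\omega^2)_{\mathbb C}$, and*
$$r_\sigma(\xi_\ell,\alpha)=c\cdot\ell([t(\alpha)]),$$
*where $c\in\overline{\mathbb Q}^\times$ is an absolute constant.*

*Proof.* Let $\theta_1,\dots,\theta_h$ be given by Lemma 2.3 with $p=1$. For $I\subset\{1,\dots,h\}$ put $X_I=X_{V\oplus U^I}$, with compatible levels. Let $Z_I$ be the generating series attached to $\varphi\otimes\bigotimes_{i\in I}\varphi_i$. We only need $|I|\leq2$.

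For $I\neq\emptyset$, the series $Z_I$ is a modular form over $\mathbb Q$ by Proposition 2.1. So is $Z_\emptyset$, by (2.1), because the $\theta_i$ have no common zero. Let $\Gamma(N)$ be a common level.

*The cycles.* For a smooth projective variety $X'$ over $F$, Gillet and Soulé [GS, §3.3] give an exact sequence
$$CH^2(X',1)\xrightarrow{\rho}\widetilde A^{1,1}(X')\xrightarrow{a}\widehat{CH}^2(X')\to CH^2(X')\to0.$$
Here $\widetilde A^{1,1}$ consists of smooth forms at both real places, modulo $\mathrm{im}\,\partial+\mathrm{im}\,\overline\partial$. The map $\rho$ sends $\sum(Y_k,f_k)$ to the class of $-\sum\log|f_k|^2\delta_{Y_k}$. The last two maps commute with pullback, and the curvature of $a(g)$ is $dd^cg$.

Lift each $Z_I$ arbitrarily to a modular form $\widehat Z_I$ over $\mathbb Q$ with coefficients in $\widehat{CH}^2(X_I)$. By (2.1) we can write
$$\widehat Z_i|_X-\widehat Z_\emptyset\theta_i=a(g_i),\qquad\widehat Z_{ij}|_{X_i}-\widehat Z_i\theta_j=a(g_{ij}).$$
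Here $g_i$ and $g_{ij}$ are holomorphic modular forms with coefficients in $\widetilde A^{1,1}(X)$ and $\widetilde A^{1,1}(X_i)$. Comparing the two resulting expressions for $\widehat Z_{ij}|_X$ gives
$$g_{ij}|_X+g_i\theta_j-g_{ji}|_X-g_j\theta_i=\rho(\xi_{ij}),\tag{3.1}$$
where $\xi_{ij}$ is a modular form over $\mathbb Q$ with coefficients in $CH^2(X,1)$.

Let $\mathcal C$ be the $\mathbb Q$-vector space of Čech $1$-cochains of $\omega^2$ for the cover of $A_{\mathbb Q}$ by the sets $\{\theta_i\neq0\}$. Then
$$\boldsymbol\xi=(\xi_{ij}/\theta_i\theta_j)_{i<j}\in CH^2(X,1)\otimes_{\mathbb Q}\mathcal C.$$
Regard $\ell$ as a linear form on cocycles, extend it to $\mathcal C$, and put $\xi_\ell=(1\otimes\ell)(\boldsymbol\xi)$.

*The regulators.* Write $\langle g\rangle=\int_{X_\sigma}g\wedge\alpha$. If $g$ is a $dd^c$-closed $(1,1)$-form on $X_{i,\sigma}$, then
$$\langle g\rangle=0.\tag{3.2}$$
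Indeed, $g$ is harmonic modulo $\mathrm{im}\,\partial+\mathrm{im}\,\overline\partial$, and $H^2(X_{i,\sigma},\mathbb C)$ is spanned by divisor classes.

Let $\vartheta_I(\tau)$ be the Kudla–Millson theta form on $X_{I,\sigma}$. It represents the cohomology class of $Z_I(\tau)$ [KM], and $\vartheta_{ij}|_{X_i}=\vartheta_i\theta_j$. Using a fixed Green operator, choose forms $b_I(\tau)$, smooth and modular in $\tau$, with
$$dd^cb_I=\vartheta_I-\mathrm{curv}(\widehat Z_I).$$
The form $b_{ij}|_{X_i}-b_i\theta_j+g_{ij}$ is $dd^c$-closed. So (3.2) gives $\langle g_{ij}\rangle=\theta_j\langle b_i\rangle-\langle b_{ij}\rangle$. Put $F_i=\langle b_i+g_i\rangle/\theta_i$. Then (3.1) becomes
$$\langle\rho(\xi_{ij})\rangle/\theta_i\theta_j=F_i-F_j.$$

By Lemma 3.1, there is a constant $c'\in\overline{\mathbb Q}^\times$ such that
$$\overline\partial_\tau b_i-c'\pi^{-1}\theta(\Psi,\varphi\otimes\varphi_i)$$
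is $dd^c$-closed on $X_{i,\sigma}$. The theta form here restricts to $\theta(\Psi,\varphi)\theta_i$ on $X_\sigma$. Applying (3.2) again gives $\overline\partial F_i=c'\pi\,t(\alpha)$.

Thus $\langle\rho(\boldsymbol\xi)\rangle\in\mathcal C\otimes\mathbb C$ is a cocycle with Dolbeault class $\pm c'\pi[t(\alpha)]$. Since $\langle\rho(\xi)\rangle=-4\pi i\,r_\sigma(\xi,\alpha)$, applying $\ell$ proves the proposition. ∎

### 3.3. Rationality of a theta kernel

Let $W$ be a space of type II with $n=3$, and let $\varphi$ be $\overline{\mathbb Q}$-valued. Then $\theta(\Phi_0,\varphi)$ is a closed $(0,4)$-form on a product $A'\times Y$. Here $A'$ is a Hilbert–Siegel variety and $Y$ is a congruence quotient attached to $W$.

**Theorem 3.4.** *The Dolbeault class of $\theta(\Phi_0,\varphi)$ on $(A'\times Y)^{an}$ comes from a rational class in*
$$H^4\big(A'\times Y,\ \omega^{3/2}\boxtimes\mathcal L_{\sigma_1}^2\mathcal L_{\sigma_2}^2\big).$$

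*Proof.* Let $\theta_1,\dots,\theta_h$ be given by Lemma 2.3 with $p=p_U$. For $I\subset\{1,\dots,h\}$ let $Y_I$ be attached to $W\oplus U^I$, with compatible small levels. Taking traces allows us to shrink levels, so we may assume that $Y_\emptyset=Y$. Put
$$\mathcal E_I=\bigotimes_\sigma\mathcal L_\sigma^2\otimes\mathcal H_{2|I|,\sigma}^\vee,\qquad\Theta_I=2^{-8|I|}\,\theta\Big(\Phi_{2|I|},\ \varphi\otimes\bigotimes_{i\in I}\varphi_i\Big),\qquad\theta_I=\prod_{i\in I}\theta_i.$$

A product of pluriharmonic polynomials in disjoint sets of variables is pluriharmonic. So multiplication by copies of $p_U$ defines, by duality, rational maps $\mathcal E_I|_{Y_J}\to\mathcal E_J$ for $J\subset I$. These maps are compatible with composition. The Fock vector $\pi^{-2}p_U(z)$ is $16p_U(y)$ times the Gaussian. Hence, as an identity of differential forms,
$$\Theta_I|_{Y_J}=\Theta_J\cdot\theta_{I\smallsetminus J}.\tag{3.3}$$

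*Step 1. For $I\neq\emptyset$ and $q\leq5$, the group $H^q(Y_I,\mathcal E_I)$ is finite dimensional and agrees with analytic cohomology. It vanishes for $q<4$.*

Here $n\geq11$, and the boundary of $Y_I^{min}$ has codimension $2n-2\geq20$. In degrees less than this codimension minus one, algebraic and analytic cohomology agree [Ha, Chapter VI]. They also agree with the cohomology of the canonical extension to a toroidal compactification, by the higher Koecher principle [La].

Put $k=2|I|$. Let $\mathbb V$ be the local system with highest weight $(k-1,k-1,0,\dots,0)$ at both places. At each place, $\mathcal L^2\otimes\mathcal H_k^\vee$ is the term of degree two in Faltings's BGG complex for this weight. The BGG spectral sequence degenerates (see [La]). So $H^q(Y_I,\mathcal E_I)_{\mathbb C}$ is a subquotient of $H^{q+4}(Y_I,\mathbb V)$.

In these degrees the last group equals intersection cohomology. By the theorem of Looijenga and Saper–Stern it is therefore $L^2$-cohomology, which is computed by unitary representations. Such a representation of $SO(n,2)^0$ with cohomology for our weight is a module $A_{\mathfrak q}(\lambda)$ of [VZ]. Since $k\geq2$, the non-compact factor of its Levi subgroup is either $SO(n-2r,2)$ with $r\geq2$, or $U(b,1)$ with $b\leq n/2$. Its cohomology starts in degree $2r$ or $n-b$, so in degree at least four. As there are two real places, $H^j(Y_I,\mathbb V)=0$ for $j<8$.

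*Step 2. For $I\neq\emptyset$, the function $\tau\mapsto[\Theta_I(\tau)]\in H^4(Y_I,\mathcal E_I)_{\mathbb C}$ is a holomorphic modular form with rational Fourier coefficients.*

It is holomorphic because $\Theta_I$ is closed on the product. To find its $T$-th coefficient, divide the sum of the terms with $T(x)=T$ by $q^T$. Pair the result with a compactly supported closed form, put $\tau=(iy1_2,iy1_2)$, and let $y\to\infty$. On a compact set, the number of lattice vectors $x$ with $T(x)=T$ and $\sum_\sigma|s|^2\leq R$ grows polynomially in $R$. So we may apply Lemma 3.2 term by term.

The limit is zero unless $T$ is totally positive. In that case it is a finite $\overline{\mathbb Q}$-linear combination of residue currents along special cycles. Each current represents the image of the local cohomology class
$$\bigotimes_\sigma\Big(p\mapsto\frac{p(x)\,w^2}{s_1s_2}\Big).$$
This class is rational. Indeed, on the cycle each $x_i$ is a rational section of $\mathcal L_\sigma^\perp/\mathcal L_\sigma$, and $ds_i$ corresponds to $w\otimes x_i$. By Step 1 and Serre duality, compactly supported forms separate the classes in $H^4$. This proves Step 2.

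*Step 3. Descent.*

The sets $\Omega_I=\{\theta_I\neq0\}$, for $I\neq\emptyset$, cover $A'$. They are affine because the $\theta_i$ are cusp forms. For $J\subset I$, let $C(J,I)$ be the Dolbeault complex of $\omega^{3/2}\boxtimes\mathcal E_J$ on $\Omega_I\times Y_J$. Consider the double complex
$$\prod_{\emptyset\neq I_0\subsetneq\cdots\subsetneq I_m}C^q(I_0,I_m),$$
whose differential in $m$ is the alternating sum of the restriction maps. Call its total complex $\mathcal T$.

Replacing $C(I_0,I_m)$ by $C(\emptyset,I_m)$ gives a complex $\mathcal T_\emptyset$. It is the barycentric Čech complex of the cover, so it computes the cohomology of $(A'\times Y)^{an}$. Restriction gives a map $\mathcal T\to\mathcal T_\emptyset$. By (3.3), the family $(\Theta_I/\theta_I)_I$, placed in the column $m=0$, is a cocycle of $\mathcal T$. Its image represents $\Theta_\emptyset$.

Functorial flasque resolutions of the algebraic sheaves give complexes $\mathcal T^{alg}\to\mathcal T_\emptyset^{alg}$ over $\overline{\mathbb Q}$, with compatible comparison maps on cohomology. By Step 1 and the Künneth formula, $C(J,I)$ has no cohomology below degree four when $J\neq\emptyset$. Its fourth cohomology is
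$$\Gamma(\Omega_I^{an},\omega^{3/2})\otimes H^4(Y_J,\mathcal E_J).$$
The algebraic complexes satisfy the same statements, with algebraic sections on $\Omega_I$. In both settings, therefore,
$$H^4(\mathcal T)=\ker\Big(\prod_IH^4(C(I,I))\to\prod_{\emptyset\neq J\subsetneq I}H^4(C(J,I))\Big).$$

By Step 2, the classes $[\Theta_I/\theta_I]$ are algebraic and rational. They are compatible algebraically, because algebraic sections inject into analytic ones. So the class of our cocycle comes from $H^4(\mathcal T^{alg})$. Its image in $H^4(\mathcal T_\emptyset^{alg})$ is the required class. ∎

Suppose now that $W$ is split. Then $SO(W)=PGSp_4$, and $Y$ is a Hilbert–Siegel variety $A$. For a $(0,5)$-form $\eta$ on $A$ with values in $\omega$, let $\theta(\Lambda,\varphi;\eta)$ be the mean value over $A$ of its contraction with $\theta(\Lambda,\varphi)$. This is a $(0,3)$-form on $A'$.

**Corollary 3.5.** *Let $\eta$ be a closed cusp form with rational class in $H^5(\overline A,\omega(-D))$. If $\pi^4\theta(\Lambda,\varphi;\eta)$ is a cusp form, then its class in $H^3(\overline{A'},\omega^{3/2})$ is rational.*

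*Proof.* Let $w_\sigma$ be the standard frame of $\mathcal L_\sigma$ on the tube domain. Under the rational isomorphism of $\mathcal L_{\sigma_1}^3\mathcal L_{\sigma_2}^3$ with the canonical bundle, $(w_{\sigma_1}w_{\sigma_2})^3$ is an algebraic multiple of $d\tau$. So if $f$ is a rational section of $\omega^2$, then $(2\pi i)^4f\cdot(w_{\sigma_1}w_{\sigma_2})^2$ has rational cube, and is itself rational.

We have $\Phi_0=\pi\Lambda$ at each place. Theorem 3.4 therefore says that $\pi^{-2}\theta(\Lambda,\varphi)$ defines a rational class with values in $\omega^{3/2}\boxtimes\omega^2$. By Lemma 2.2, its Künneth component of type $(3,1)$ lies in $H^3(A',\omega^{3/2})\otimes H^1(\overline A,\omega^2)$. Contracting with $\eta$ gives a rational class in $H^3(A',\omega^{3/2})$.

The Serre pairing contributes a factor $\pi^6$. Thus this class and an algebraic multiple of $\pi^4\theta(\Lambda,\varphi;\eta)$ have the same integrals against compactly supported closed forms on $A'$. To see this, replace $\eta$ by a compactly supported representative, which is allowed because theta functions have moderate growth. The corollary follows from Lemma 2.2. ∎

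## 4. The regulator determinant

### 4.1. Yoshida lifts

Let $B_\sigma$ be the quaternion algebra ramified at $v_0$ and at the real place different from $\sigma$. With the reduced norm, these are the two quadratic spaces that uniformize a surface $X$ of type I. By (S3), both $\pi_{i,v_0}$ are twists of the Steinberg representation. So $\pi_i$ transfers to a representation $\pi_i^{B_\sigma}$ of $PB_\sigma^\times(\mathbb A)$, whose finite part does not depend on $\sigma$.

We use the following facts from [Ro] and [We, Chapter 5].

- The theta lift of $\pi_1^{B_\sigma}\otimes\pi_2^{B_\sigma}$ from $GSO(B_\sigma)$ is a non-zero irreducible cuspidal representation $\Pi^\sigma$ of $PGSp_4(\mathbb A)$.
- Its finite part $\Pi_f$ does not depend on $\sigma$. Its component at $\sigma$ is the generic limit of discrete series $\Pi_{gen}$. Its component at the other real place is the holomorphic limit $\Pi_{hol}$ of weight two.
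- The representations $\Pi^{\sigma_1},\Pi^{\sigma_2}$ occur with multiplicity one. They are the only cuspidal representations with finite part $\Pi_f$.

The representations $\Pi_{hol}$ and $\Pi_{gen}$ are the two summands of the representation of $SO(3,2)$ induced from the weight two discrete series of its Levi subgroup $GL_2(\mathbb R)$. Their coherent cohomology for $\omega^2$ is one dimensional, in degree zero and degree one respectively [H1].

The $\pi_i$ are not dihedral and are not twists of each other. So $\Pi_f$ has no quadratic self-twist, and it is not nearly equivalent to a constituent of an Eisenstein series. Coherent cohomology is computed by automorphic forms [Su]. Hence the Hecke eigenspace of $\Pi_f$ in $H^1(\omega^2)$ of the compactified $PGSp_4$ Shimura varieties is cuspidal. Its $\Pi_f$-isotypic part is a rational direct summand
$$\Pi_f\otimes H,\qquad H=\mathbb Ce_{\sigma_1}\oplus\mathbb Ce_{\sigma_2}.\tag{4.1}$$
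Here $e_\sigma$ belongs to $\Pi^\sigma$. The two lines are orthogonal. The plane $H$ has a rational structure, but the lines need not be rational.

Distinct quadratic twists of $\Pi^\sigma$ are orthogonal. Restriction to a connected component therefore preserves the norms of the forms in (4.1), and we use it without further comment.

### 4.2. Norms of theta lifts

We consider lifts of a cuspidal representation $\varrho$ from $SO(V)$ to genus two in two cases.

- **(a)** $V=B_\sigma$ and $\varrho=\pi_1^{B_\sigma}\otimes\pi_2^{B_\sigma}$. Put $s_0=\frac12$ and $L(\varrho)=L(1,\pi_1\times\pi_2)$.
- **(b)** $V$ is split of dimension five and type II, and $\varrho=\Pi^\sigma\otimes\chi$ with $\chi^2=1$. Put $s_0=0$ and $L(\varrho)=L(\frac12,\pi_1\otimes\chi)L(\frac12,\pi_2\otimes\chi)$.

The local components of $\varrho$ have rational structures. Their product is a rational structure on $\varrho$, determined up to a scalar. On it the inner product is algebraic, up to a common scalar.

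**Proposition 4.1.** *Let $\theta=\sum_j\theta(\phi_j,f_j)$ be a finite sum of theta lifts, where the Schwartz functions $\phi_j$ and the non-zero vectors $f_j\in\varrho$ are rational. Then $\theta$ is cuspidal, and*
$$\|\theta\|^2\in\overline{\mathbb Q}\cdot\pi^{-12}L(\varrho)\,\|f_1\|^2.$$

*Proof.* The lifts of $\varrho$ to genus one vanish. In case (a) this holds because $\pi_2$ is not a twist of $\pi_1$. In case (b) it holds because $\varrho$ is tempered. So $\theta$ is cuspidal by the tower property.

The Rallis inner product formula [GQT, §11], [Ya] expresses $\|\theta\|^2$, up to a factor in $\mathbb Q$, by doubling zeta integrals at $s_0$ for the Tamagawa measure. The formula is stated for $O(V)$. An element of $O(V)(F)$ of determinant $-1$ carries $\varrho$ to an orthogonal space in case (a), and can be taken central in case (b). So we may use zeta integrals over $SO(V)(\mathbb A)$. In case (a), the absence of self-twists shows that the inner product on $SO(V)$ agrees with that on the adjoint group.

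Use the local measures of a gauge form. At an unramified place, the zeta integral is
$$\frac{L_v(s+\frac12,\varrho)}{d_v(s)\,\Delta_v},\qquad d(s)=\zeta_F(2s-2s_0+2)\,\zeta_F(2s-2s_0+4).\tag{4.2}$$
Here $\Delta=\zeta_F(2)^2$ in case (a), and $\Delta=\zeta_F(2)\zeta_F(4)$ in case (b). At every finite place, the zeta integral of rational data is a rational function of $q_v^{-s}$ with algebraic coefficients. All local integrals converge at $s_0$, since $\varrho$ is tempered.

By the Siegel–Klingen theorem, $d(s_0)\sim\pi^{12}$. Likewise $\Delta\sim\pi^8$ in case (a), and $\Delta\sim\pi^{12}$ in case (b). It remains to show that each real place contributes an element of $\overline{\mathbb Q}\pi^4$ in case (a), and of $\overline{\mathbb Q}\pi^6$ in case (b).

At a definite place this follows from $\mathrm{vol}(SO(4))\sim\pi^4$. At an indefinite place the group is split. The local representation is a constituent of the spherical principal series with exponents $\nu=(1,0)$ in case (a), and $\nu=(\frac12,\frac12)$ in case (b).

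For $\mathrm{Re}(s)\gg0$, apply the multiplicativity of doubling integrals [LR]. It computes the zeta integral by a product of rank one intertwining operators on the doubled group, followed by two integrals over $GL_1(\mathbb R)$ and by averages over the maximal compact subgroup. On each $SO(2)$-type, a rank one operator acts by its spherical eigenvalue times an element of $\mathbb Q(s)$. The integrals over $GL_1(\mathbb R)$ are linear combinations of beta integrals
$$\int_{\mathbb R^\times}|t|^{a+\nu_i}\,t^j\,(1+t^2)^{-a-l}\,d^\times t,\qquad a\in s+\tfrac12\mathbb Z,\quad j,l\in\mathbb Z.$$
Such an integral vanishes for odd $j$. For even $j$ it is the integral with $j=l=0$ times an element of $\mathbb Q(s)$.

Hence the zeta integral of rational data lies in $\overline{\mathbb Q}(s)Z^0(s)$, where $Z^0$ is the spherical integral. For spherical data these steps are those of the unramified calculation. They give (4.2), up to an algebraic constant and a power of $2^s$, with every local zeta factor replaced by $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. The numerator is $\prod_{i,\pm}\Gamma_{\mathbb R}(s+\frac12\pm\nu_i)$. So the leading coefficient of $Z^0$ at $s_0$ is an algebraic multiple of
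$$\frac{\pi^{-1}}{\pi^{-3}\pi^{-2}}=\pi^4\ \text{ in case (a)},\qquad\frac1{\pi^{-3}\pi^{-3}}=\pi^6\ \text{ in case (b)}.\qquad∎$$

**Lemma 4.2.** *In case (b), assume that $L(\varrho)\neq0$. Then in both cases the theta lift of $\varrho$ is non-zero. It remains non-zero when the archimedean data are fixed as follows: in case (a), $\Psi$ paired with a product of a holomorphic and an antiholomorphic $1$-form; in case (b), $\Lambda$ paired with a harmonic $(0,5)$-form.*

*Proof.* For case (a), the first assertion was recalled in §4.1. In case (b), each $\varrho_v$ has a unique extension to $O(V_v)$ with non-zero lift to $Mp_4$. On this extension, $-1$ acts by $\epsilon(\frac12,\varrho_v)$ (see [GSa] and [GI, §5]). The product of these signs is $1$, since $L(\varrho)\neq0$. So the product of the extensions is automorphic. By [Ya], a cuspidal lift in this range is non-zero exactly when all local lifts and the central value are non-zero.

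For the second assertion we use a theorem of Howe [Hw]. Suppose that a representation of $O(n,2)$ has a non-zero lift. Then the quotient map from $\mathcal F$ is injective on the joint harmonics of any of its $O(n)\times O(2)$-types of minimal degree. Write $(l,k)$ for the type given by harmonic polynomials of degree $l$ in the positive variables and $k$ in the negative ones.

In case (a), the relevant coefficients of $\Psi$ are the traceless symmetric parts of $z_{\alpha i}z_{\beta j}$. They are joint harmonics of type $(2,0)$. The extension of $\varrho_\sigma$ that contains this type is the lift of the weight two discrete series of $SL_2(\mathbb R)$ [Li]. So it also has a non-zero lift to genus two.

In case (b), the relevant coefficients of $\Lambda$ are the $u_i'u_j'$, and the $z_{\alpha i}u_j'$ made traceless in $(i,j)$. They are joint harmonics of types $(0,2)$ and $(1,1)$. These are the lowest types of $\Pi_{hol}$ and $\Pi_{gen}$. Both representations have root number $1$, so $-1$ acts trivially on their extensions, as it does on polynomials of degree two.

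In each case the type occurs with multiplicity one. Every type of the local representation has degree at least two, because the weights of the weight two discrete series have absolute value at least two. So Howe's theorem applies. ∎

### 4.3. The covolume of $H$

Let $C$ be the tower of Shimura curves over $F$ that is uniformized by $PB_\sigma^\times$ at $\sigma$. Put
$$q_{i,\sigma}=\int_{C_\sigma}|\eta\wedge\overline\eta|,$$
where $\eta$ is any non-zero rational holomorphic differential belonging to $\pi_i$. This is well defined up to $\sim$. Let $Q=\prod_{i,\sigma}q_{i,\sigma}$.

Assume (NV), and put $L^\pm=L(\frac12,\pi_1\otimes\chi^\pm)L(\frac12,\pi_2\otimes\chi^\pm)$. Let $\mathbf f_i$ be the normalized newform of $\pi_i$. The characters $\chi^\pm$ have opposite signs at each real place, so Shimura [Sh1] gives
$$L(\tfrac12,\pi_i\otimes\chi^+)L(\tfrac12,\pi_i\otimes\chi^-)\sim\pi^6\|\mathbf f_i\|^2.$$
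Since $\pi_i$ is in the discrete series at a finite place, the factorization theorem of Harris [H2] gives $\pi^6\|\mathbf f_i\|^2\sim q_{i,\sigma_1}q_{i,\sigma_2}$. Hence
$$L^+L^-\sim Q.\tag{4.3}$$

**Proposition 4.3.** *Assume (NV). Let $v\in\Pi_f$ be rational and non-zero, and let $b_1,b_2$ be a rational basis of $P=v\otimes H$. Then $\|b_1\wedge b_2\|\sim\pi^{-10}Q^{1/2}$.*

*Proof.* Let $P^*$ be the image of $P$ under the Hodge star. The summand of $H^5(\omega(-D))$ dual to (4.1) is rational, and $\overline v$ is rational up to a scalar. So $P^*$ has a rational basis $b_1^*,b_2^*$. It is the orthogonal sum of two lines $\mathbb C\eta_\sigma$, with $\eta_\sigma$ belonging to $\Pi^\sigma$.

For $c\in F^\times$, let $\chi_c$ be the character of $F(\sqrt c)$. Write $\chi^+\chi^-=\chi_{-a}$, with $a$ totally positive. Let $W^+$ be the split five dimensional space of discriminant one, and let $W^-$ be $W^+$ with its form scaled by $a$. Let $\Sigma^{\sigma,\pm}$ be the theta lift of $\Pi^\sigma\otimes\chi^\pm$ from $SO(W^\pm)$ to $Mp_4$. By Lemma 4.2 and Howe duality, it is a non-zero irreducible cuspidal representation. Its finite part $\Sigma_f^\pm$ does not depend on $\sigma$. We claim that, as spaces of automorphic forms,
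$$\overline{\Sigma^{\sigma_1,+}}=\Sigma^{\sigma_2,-},\qquad\overline{\Sigma^{\sigma_2,+}}=\Sigma^{\sigma_1,-}.\tag{4.4}$$

*Finite places.* The conjugate of a lift from $W^+$ is the lift from $W^+$ scaled by $-1$. At a finite place where $-a$ is a square, this is the lift that defines $\Sigma_f^-$.

At any other finite place, $\Pi_f$ is unramified. There $\Pi_f\otimes\chi^+$ is an irreducible principal series induced from unitary characters $\mu_1,\mu_2$. Its lift from $W^+$ scaled by $c$ is the genuine principal series induced from $\chi_c\mu_1,\chi_c\mu_2$ [GSa, §8]. Twisting by $\chi_{-a}$ multiplies each $\mu_i$ by $\chi_{-a}$. Since $\chi_a\chi_{-a}=\chi_{-1}$, the two sides of (4.4) have the same component at this place too.

*Real places.* By [AB], the lifts of $\Pi_{gen}$ and $\Pi_{hol}$ are limits of discrete series. Their lowest types can be read from the joint harmonics in Lemma 4.2. They are $(\frac32,-\frac12)$ and $(\frac12,-\frac32)$, so the two lifts are conjugate to each other.

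*Multiplicity one.* We now know that the two sides of each equality in (4.4) are isomorphic. Let $\Sigma$ be any cuspidal representation isomorphic to $\Sigma^{\sigma,-}$. Its local lifts to $O(W^-)$ are non-zero, and $L^-\neq0$. So its global lift is non-zero by [Ya]. This lift is cuspidal by temperedness, and it equals $\Pi^\sigma\otimes\chi^-$ by multiplicity one for $PGSp_4$. By adjointness, $\Sigma$ is not orthogonal to $\Sigma^{\sigma,-}$. Hence $\Sigma^{\sigma,-}$ has multiplicity one, and (4.4) follows.

Twisting by $\chi^\pm$ multiplies forms by signs on the connected components of the Shimura variety. It therefore preserves norms and rational structures. For rational Schwartz functions $\varphi^\pm$, define maps on $P^*$ by
$$\Theta^\pm(\eta)=\pi^4\,\theta(\Lambda,\varphi^\pm;\eta\otimes\chi^\pm).$$
By Corollary 3.5, applied on each component, they send rational classes to rational classes.

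The local Howe functionals are unique up to scalars, and so they are rational up to scalars. Thus $\Theta^\pm(\eta_\sigma)$ is the product of a non-zero archimedean vector of lowest type and a rational vector $v^\pm\in\Sigma_f^\pm$ that does not depend on $\sigma$. As $\varphi^\pm$ varies, every rational vector occurs. Choose $\varphi^\pm$ so that $v^+\neq0$ and $v^-$ is a non-zero multiple of $\overline{v^+}$. By (4.4), the Hodge star then exchanges the planes $\Theta^+(P^*)$ and $\Theta^-(P^*)$.

The forms $\Theta^\pm(\eta_{\sigma_1})$ and $\Theta^\pm(\eta_{\sigma_2})$ are orthogonal. Proposition 4.1 gives $\|\Theta^\pm(\eta_\sigma)\|^2\sim\pi^{-4}L^\pm\|\eta_\sigma\|^2$. Therefore
$$\|\Theta^\pm b_1^*\wedge\Theta^\pm b_2^*\|\sim\pi^{-4}L^\pm\,\|b_1^*\wedge b_2^*\|.$$
Applying (2.3) on $A'$ and using (4.3), we obtain
$$\pi^{-8}Q\,\|b_1^*\wedge b_2^*\|^2\sim\pi^{-12}.$$
Applying (2.3) to $P$ and $P^*$ now gives $\|b_1\wedge b_2\|\sim\pi^{-12}\cdot\pi^2Q^{1/2}$. ∎

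### 4.4. Proof of Theorem 1.2

Let $\mathcal V$ be the direct limit of $\mathrm{Hom}(\mathrm{Jac}\,C,S)\otimes\mathbb Q$ over the tower. By (S2) and Faltings's theorem, $\mathcal V\otimes_{E,\iota_i}\mathbb C$ is the finite part of $\pi_i^{B_\sigma}$. The maps $p\mapsto p^*\omega_{i,\sigma}$ and $p\mapsto\overline{p^*\omega_{i,\sigma}}$ extend linearly to Hecke-equivariant isomorphisms onto the corresponding spaces of differentials on $C_\sigma$.

The adjoint group of $GSpin(B_\sigma)$ is $PB_\sigma^\times\times PB_\sigma^\times$. So there is a finite map $X\to C\times C$ over $F$. For $p_1,p_2\in\mathcal V$, let $\alpha_\sigma(p_1,p_2)$ be the pullback to $X_\sigma$ of $p_1^*\omega_{1,\sigma}\boxtimes\overline{p_2^*\omega_{2,\sigma}}$.

Since $\mathrm{vol}(X_\sigma)\sim\pi^2$, the form $t(\alpha)$ of Proposition 3.3 is an algebraic multiple of the theta lift of $\alpha$ for the measure of mass one. We normalize it to be that lift. By Howe duality for similitude groups [GT] and Lemma 4.2, we can scale the vectors $e_\sigma$ so that
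$$t(\alpha_\sigma(p_1,p_2))=e(\varphi,p_1,p_2)\otimes e_\sigma.$$
Here $e$ is a non-zero trilinear map with values in the rational structure of $\Pi_f$. It does not depend on $\sigma$.

After multiplying $p_1,p_2$ by an integer, we may assume that they come from morphisms $C\to S$. Let $j:X\to S$ be induced by $(x,y)\mapsto p_1(x)+p_2(y)$.

By (S1), the divisor classes on $S_\sigma$ lie in the span of the two forms $\omega_{i,\sigma}\wedge\overline{\omega_{i,\sigma}}$. So $\omega_{1,\sigma}\wedge\overline{\omega_{2,\sigma}}$ integrates to zero over every curve. Its pullback by $j$ is therefore orthogonal to all divisor classes, and is cohomologous to
$$\alpha_\sigma=\alpha_\sigma(p_1,p_2)+\mathrm{sw}^*\alpha_\sigma(p_2,p_1),$$
where $\mathrm{sw}$ exchanges the two factors of $C\times C$.

This exchange is induced by the main involution $\iota$ of $B_\sigma$, which fixes $\Psi$. Hence
$$t(\alpha_\sigma)=v\otimes e_\sigma,\qquad v=e(\varphi,p_1,p_2)+e(\varphi\circ\iota,p_2,p_1).$$
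Choose a $\mathbb Q$-valued $\varphi$ and $p_1,p_2$ so that the first term of $v$ is non-zero. Replacing $p_1$ by $cp_1$, with $c\in E$, multiplies the two terms by $\iota_1(c)$ and $\iota_2(c)$. So we can arrange that $v\neq0$.

The forms $t_\sigma=t(\alpha_\sigma)$ are then an orthogonal basis of $P=v\otimes H$. When it is non-zero, the form $\alpha_\sigma(p_1,p_2)$ has squared norm $\sim\pi^{-2}q_{1,\sigma}q_{2,\sigma}$. Proposition 4.1 therefore gives
$$\|t_\sigma\|^2\sim\pi^{-14}L(1,\pi_1\times\pi_2)\,q_{1,\sigma}q_{2,\sigma},$$
and so
$$\|t_{\sigma_1}\wedge t_{\sigma_2}\|\sim\pi^{-14}L(1,\pi_1\times\pi_2)\,Q^{1/2}.$$
Write $t_{\sigma_1}\wedge t_{\sigma_2}=\delta\cdot b_1\wedge b_2$ in $\bigwedge^2P$, for a rational basis $b_1,b_2$. Proposition 4.3 gives
$$|\delta|\sim\pi^{-4}L(1,\pi_1\times\pi_2).$$

By Lemma 2.2, the classes $b_1,b_2$ are linearly independent in $H^1(A_{\mathbb Q},\omega^2)\otimes\overline{\mathbb Q}$. Choose $\mathbb Q$-linear forms $\ell_1,\ell_2$ on $H^1(A_{\mathbb Q},\omega^2)$ with $\det(\ell_k(b_i))\neq0$. Put $\xi_k=j_*\xi_{\ell_k}\in CH^2(S,1)$. Then Proposition 3.3 gives
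$$\det\big(r_{\sigma_i}(\xi_k)\big)\sim\det\big(\ell_k(t_{\sigma_i})\big)=\delta\cdot\det\big(\ell_k(b_i)\big)\sim\delta.$$
The left side is real, so it is an algebraic multiple of $|\delta|$. Together with (1.1), this proves (1.2). ∎

## 5. An example: Real multiplication

### 5.1. Proof of Theorem 1.1

Assume that $E$ is a field. We must verify (NV). The root number of $\pi_1\otimes\chi$ is $\prod_vw_v(\chi_v)$, where
$$w_v(\chi_v)=\epsilon(\tfrac12,\pi_{1,v}\otimes\chi_v)\,\chi_v(-1).$$
At a prime of good reduction, $w_v=1$. At a real place, $w_v=-\chi_v(-1)$. At $v_0$, where $\pi_1$ is a twist of the Steinberg representation, $w_{v_0}$ takes both signs.

So we can prescribe $\chi^+$ at the real places and the bad primes in such a way that the root number is $1$. Prescribe $\chi^-$ to have the same components at the bad primes and the opposite components at the real places. There are two real places, so its root number is also $1$.

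By the theorem of Friedberg and Hoffstein [FH], each of these two families of quadratic characters contains a character with $L(\frac12,\pi_1\otimes\chi^\pm)\neq0$. The representation $\pi_2$ is the Galois conjugate of $\pi_1$. So $L(\frac12,\pi_2\otimes\chi^\pm)\neq0$ by Shimura's reciprocity law for critical values [Sh1]. Thus (NV) holds, and Theorem 1.2 applies. ∎

### 5.2. Newforms of squarefree level

Suppose that $F$ has narrow class number one. Let $\mathbf f$ be a newform of parallel weight two, trivial character and squarefree level $\mathfrak n\neq(1)$, with real quadratic Hecke field. It defines a semistable abelian surface $S$, which has toric reduction at the primes dividing $\mathfrak n$.

An inner twist or self-twist of $\mathbf f$ would be unramified at all finite places, and hence trivial. So (S1)–(S3) hold, and Theorem 1.1 applies to $S$.

If $\mathfrak n$ is not stable under $\mathrm{Gal}(F/\mathbb Q)$, then $M$ is not isomorphic to its conjugate. Its induction to $\mathbb Q$ is then irreducible of rank eight, so (1.2) does not split into two formulas of rank one.
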